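\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Bx}{\mathcal B}
\newcommand{\lr}{\leftrightarrow}

\begin{document}
\title{Boundary Points of Conformal Curves in the Potts Model:\\ Exact Calculation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the self-dual Fortuin--Kasteleyn model on a square-lattice strip of width $L$, with one side
wired and the other free. For every real $0<q<4$ we prove that a site of the free side is connected to
the wired side with probability $(A(q)+o(1))L^{d_b-1}$, where $d_b=2-8/\kappa$, and we find $A(q)$ in
closed form. At $q=4$ the probability is $(2/\pi+o(1))\log L/L$. For $1\le q\le4$ this determines, up to
constants, the half-plane one-arm probability and the mean number of boundary sites of a square reached
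from a wired segment. Together with the recent convergence theorem to SLE$_\kappa$, it gives the exact
prefactor of this number for $1\le q<4$.
\end{abstract}

\section{Introduction}

A critical interface in two dimensions carries two kinds of information. Its shape at large scales is
universal and is described by the Schramm--Loewner evolution (SLE) \cite{Schramm,RS}. The number of
lattice sites that it visits, which is what a simulation records, involves all scales down to the lattice
spacing. The limiting shape can determine this number at best up to a factor $L^{o(1)}$, where $L$ is the
size of the system.

The shape of Fortuin--Kasteleyn (FK) interfaces is now understood. Convergence to SLE was first proved
for site percolation \cite{Smirnov} and for the Ising model \cite{CDHKS}. Recent preprints establish it on
the square lattice for $1\le q\le4$ \cite{OA1} and for $0<q<1$ \cite{OA2}; see also \cite{ADHLM} for
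$q=4$. For $1\le q<4$ the length of the interface, divided by the pure power $L^{d_f}$, is also shown to
converge, with a normalizing constant that is not evaluated \cite{OA3}.

Less is known about the points where the interface touches the boundary. Gliozzi and Rajabpour \cite{GR}
counted the boundary sites of a square reached by the clusters of a boundary segment, for $q=1$, $2$ and
$(3+\sqrt5)/2$. They fitted the mean to a constant times $L^{d_b}$ and found exponents close to the SLE
value $d_b=2-8/\kappa$. Sharp lattice estimates exist in two cases. For $q=1$, the strip formula of Ikhlef
and Ponsaing \cite{IP}, whose proof was completed by Zhou \cite{Zhou}, shows that the half-plane one-arm
probability is of order $n^{-1/3}$. For $q=2$ the fermionic observable gives the order $n^{-1/2}$
\cite{DHN} and the scaling limits of boundary connection probabilities \cite{CF}. Both methods are special
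to their value of $q$, and we know of no estimate up to constants for any other value. At $q=4$ field
theory predicts logarithmic corrections \cite{Cardy,AQ}.

In this article we obtain the boundary touching probability in a strip, with its amplitude, for all
$0<q\le4$. This includes the logarithm at $q=4$, and the range $q<1$, where the FKG inequality fails. For
$1\le q<4$ we then compute both parameters of the fit in \cite{GR}.

The proof starts from the Bethe ansatz with a boundary field \cite{ABBBQ,OB}. We continue the Bethe roots
in the anisotropy, as in \cite{YY,DKKMT}, and control them by an integral equation of the type introduced
in \cite{KBP,DdV}. The answer is governed by the largest roots. That these should scale to the spectrum of
a Schr\"odinger operator is the ODE/IM correspondence of Dorey and Tateo and of Bazhanov, Lukyanov and
Zamolodchikov \cite{DT,BLZ}; see \cite{GKL} for the lattice formulation and \cite{CM} for rigorous results
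on the limiting equations. We prove the case that we need, including the convergence of the lattice roots.

\section{Definition and Theory}

The self-dual FK model on a finite subgraph of $\Z^2$ gives a set of open bonds the weight
$(\sqrt q)^{\#\text{bonds}}q^{\#\text{clusters}}$. The sites of a wired boundary arc count as a single site.
For $0<q\le4$ we write
\begin{equation}
\sqrt q=2\cos\gamma,\qquad \gamma=\frac{\pi a}2,\qquad 0\le a<1,\qquad \sigma=1-a .
\end{equation}
The SLE parameter is $\kappa=4\pi/(\pi-\gamma)$. The SLE curve has dimension $d_f=1+\kappa/8$
\cite{Beffara}, and its boundary points have dimension $d_b=2-8/\kappa$ \cite{AS}. Thus $d_b=a$ and
$\sigma=8/\kappa-1$. The sign $\sim$ means that a ratio tends to one, and $\asymp$ that it stays between
positive constants. Constants may depend on $q$.

Take the rectangle $[-M,M]\times[0,L]$ with its top side wired and the other sides free. Let $P_L$ be the
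limit, as $M\to\infty$, of the probability that the origin is connected to the top side. The limit exists
for all $q>0$ by the Perron--Frobenius theorem (Section~\ref{s:exact}). It is the probability that the
interface running along the strip touches the free side at a given site.

\begin{theorem}\label{t:strip}
For $0<q<4$ one has $P_L\sim A(q)L^{-\sigma}$ as $L\to\infty$, where
\begin{equation}\label{A}
A(q)=\frac{\sqrt\pi\,\Gamma(2-\frac{3a}2)}{8\sin(\frac{\pi a}4)\,\Gamma(\frac{3-a}2)}
\left(\frac{4\sqrt2\,\Gamma(\frac1a)}{\sqrt\pi\,\Gamma(\frac1a-\frac12)}\right)^{a}.
\end{equation}
For $q=4$ one has $P_L\sim\dfrac2\pi\,\dfrac{\log L}{L}$.
\end{theorem}

\begin{table}[htb]
\caption{Exponent and amplitude for the three models simulated in \cite{GR}.}
\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|}
\hline
$q$&$d_b$&$A(q)$\\
\hline
$1$&$2/3$&$\sqrt\pi\big/\big(2\Gamma(7/6)\big)$\\
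$2$&$1/2$&$\big((1+\sqrt2)/2\big)^{1/2}$\\
$(3+\sqrt5)/2$&$2/5$&$18^{1/5}\sqrt\pi\,\Gamma(7/5)\big/\big(8\sin(\pi/10)\Gamma(13/10)\big)$\\
\hline
\end{tabular}
\end{center}
\end{table}

Let $\Bx_n=[-n,n]\times[0,n]$, and let $\partial\Bx_n$ consist of its top and lateral sides. Let $\pi_+(n)$
be the probability of $0\lr\partial\Bx_n$ in the upper half-plane with free boundary. In the setting of
\cite{GR}, an $L\times L$ square is wired on a centred segment of length $L/4$ of one side and is free
elsewhere. Let $\mathcal N_L$ be the mean number of sites of the free arc that are connected to the wired arc.

\begin{theorem}\label{t:order}
For $1\le q<4$ one has $\pi_+(n)\asymp n^{-\sigma}$ and $\mathcal N_L\asymp L^{d_b}$. For $q=4$ one has
$\pi_+(n)\asymp(\log n)/n$ and $\mathcal N_L\asymp(\log L)^2$.
\end{theorem}

These two theorems do not use SLE. The next one uses the following two results, the first of which is
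at present a preprint.
\begin{itemize}
\item[(S1)] \cite[Theorem 1.1(i)]{OA1} Let $1\le q\le4$. Suppose that lattice polygons with two marked
points converge, uniformly as parametrized marked curves, to the boundary of a bounded Jordan domain. Then
the interface between the wired and free arcs converges in law to chordal SLE$_\kappa$, in the uniform
metric modulo reparametrization.
\item[(S2)] \cite{Lawler} For $4<\kappa<8$, the probability that SLE$_\kappa$ from $0$ to $\infty$ in the
half-plane comes within distance $\varepsilon$ of the point $1$ is asymptotic to a positive constant times
$\varepsilon^{8/\kappa-1}$ as $\varepsilon\to0$.
\end{itemize}

\begin{theorem}\label{t:square}
Let $1\le q<4$. Let $D$ be an axis-parallel rectangle whose boundary is divided by two points into a wired
arc and a free arc $\mathcal F$. Let $\Phi$ map $D$ conformally onto $\R\times(0,1)$, sending these points to the two
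ends. Let $x$ be an interior point of $\mathcal F$ other than a corner, and let $x_L$ be the boundary site nearest to
$Lx$. Then, for the model on $LD$,
\begin{equation}\label{square}
\mathbb P(x_L\lr\text{wired arc})\sim A(q)\,|\Phi'(x)|^{\sigma}L^{-\sigma},\qquad
\mathcal N_L\sim A(q)\Big(\int_{\mathcal F}|\Phi'(x)|^{\sigma}|dx|\Big)L^{d_b}.
\end{equation}
\end{theorem}

In the language of conformal field theory, $\sigma$ is the weight $h_{1,3}$, and $A(q)$ fixes the lattice
normalization of the boundary field $\phi_{1,3}$.

\section{Proofs}

Put $N=2L+1$. We first construct a solution of the Bethe equations and express $P_L$ through it. We then
take $L\to\infty$, and finally pass from the strip to other domains.

\subsection{The Bethe roots}

Here $0\le a\le1$, and formulas at $a=0$ are understood as limits. We write
$\hat f(k)=\int e^{ikx}f(x)\,dx$. For $0<m\le1$ let
$F_m(x)=\frac1\pi\arctan\big(\cot(m\gamma)\tanh\frac{ax}2\big)$, so that
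\begin{equation}\label{Fm}
F_m'(x)=\frac a{2\pi}\,\frac{\sin m\pi a}{\cosh ax-\cos m\pi a},\qquad
\widehat{F_m'}(k)=\frac{\sinh\pi(\frac1a-m)k}{\sinh(\pi k/a)} .
\end{equation}
Set $K=F_1'$, $p=F_{1/4}+F_{3/4}$ and $\beta(x)=F_1(x)+F_1(2x)$. The kernel $K$ is even, nonnegative,
nonincreasing on $[0,\infty)$ and $O(x^{-2})$. It has mass $\sigma$, and $\hat K\ge0$.

Given $0<x_1<\dots<x_L$, put $x_0=0$ and $x_{-j}=-x_j$. The Bethe equations are
\begin{equation}\label{bethe}
z(x_j)=j\quad(1\le j\le L),\qquad z(x)=Np(x)+\beta(x)-\sum_{|k|\le L}F_1(x-x_k).
\end{equation}
Their Jacobian is
\begin{equation}\label{J}
J_{jk}=z'(x_j)\delta_{jk}+K(x_j-x_k)-K(x_j+x_k).
\end{equation}
The last two terms are the matrix $(K(x_j-x_k))_{|j|,|k|\le L}$ restricted to odd vectors. Since
$\hat K\ge0$, the matrix $J$ is positive definite whenever all $z'(x_j)$ are positive.

Let $g(x)=\frac1\pi\arctan(\sqrt2\sinh x)$, for which $\widehat{g'}=\cosh(\pi k/4)/\cosh(\pi k/2)$. Define
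$R$ by $\hat R=\hat K/(1+\hat K)$, and put $b=\beta-R*\beta$. From \eqref{Fm} one finds $p=g+K*g$ and
\[
\hat R=\frac{\sinh\pi(\frac1a-1)k}{2\sinh\pi(\frac1a-\frac12)k}\cdot\frac1{\cosh(\pi k/2)},\qquad
\widehat{b'}=\frac{\sinh\frac\pi2(\frac1a-1)k}{\sinh\frac\pi2(\frac1a-\frac12)k}\cdot\widehat{g'} .
\]
As in \eqref{Fm}, each quotient of hyperbolic sines is the transform of a nonnegative function. Also
$1/\cosh(\pi k/2)$ is the transform of $1/(\pi\cosh x)$. Hence
\begin{equation}\label{R}
R\ge0,\qquad \int R=r:=\frac\sigma{1+\sigma}\le\frac12,\qquad \|R'\|_1\le\frac{2r}\pi,\qquad \|R''\|_1\le r .
\end{equation}
Moreover $b$ is odd, $b'\ge0$, $b''$ is bounded, and $b(x)\to r$ as $x\to\infty$. By Dini's theorem the
last limit is uniform in $a\in[0,1]$.

Introduce
\[
n(x)=\tfrac12\sum_{|k|\le L}\operatorname{sgn}(x-x_k),\qquad s=z-n,\qquad u=Ng-n,\qquad
\tau=N(\tfrac12-g).
\]
The sum in \eqref{bethe} equals $K*n$. Therefore
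\begin{equation}\label{nlie}
z=Ng+\beta+K*u=Ng+b+R*s,\qquad u=s-b-R*s .
\end{equation}
On $x\ge0$ we have $\tau\asymp Ne^{-x}$ and $Ng'\ge\frac34\tau$. For the latter, put
$\cot\varphi=\sqrt2\sinh x$. Then $Ng'/\tau=\varphi^{-1}\sin\varphi\,(1+\sin^2\varphi)^{1/2}$. This exceeds
$0.9$ for $\varphi\le\pi/4$, and is at least $\frac2\pi\sqrt{3/2}>\frac34$ for $\pi/4\le\varphi\le\pi/2$.

\begin{lemma}\label{l:roots}
For all large $L$, the equations \eqref{bethe} have a solution that is continuous in $a\in[0,1]$, analytic
in $a\in(0,1)$, and satisfies
\begin{equation}\label{bounds}
|s|\le1,\qquad |u|\le2,\qquad 0.45\le\tau(x_L)\le2,\qquad z'\ge\tau/30\ \text{ on }[0,x_L].
\end{equation}
\end{lemma}

\begin{proof}
We first show that any solution with $m:=\sup|s|\le1.01$ satisfies \eqref{bounds}. For $x>x_L$ we have
\[
s=-\tau+b+R*s,\qquad s(x_L+)=-\tfrac12 .
\]
Thus $\tau(x_L)\le2$, and $x_L\ge\log L-C$. For large $L$, uniformly in $a$, it follows that
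$b\ge r-0.01$ on $[x_L,\infty)$. So $b+R*s\ge-0.015$ there, and $\tau(x_L)\ge0.485$.

Wherever $x\ge0$ and $\tau(x)\ge0.45$, equations \eqref{R} and \eqref{nlie} give
\[
z'\ge\tfrac34\tau-1.01/\pi\ge\tau/30 .
\]
Hence $|s|\le\frac12$ on $[0,x_L]$, and $s\ge-\frac12$ beyond $x_L$ as long as $\tau\ge0.45$. Where
$\tau<0.45$ we have $s\ge-0.465$. Finally $s\le r+rm\le(1+m)/2$ beyond $x_L$. Since $s$ is odd, this gives
$m\le1$, and $|u|\le2$ follows from \eqref{nlie}.

At $a=1$ we have $K=\beta=0$, and $g(x_j)=j/N$ is a solution with $m=\frac12$. Under \eqref{bounds} the
matrix $J$ is invertible, so a solution continues analytically to nearby $a$, with $m\le1.01$ and hence
with \eqref{bounds}. Along the branch the roots stay bounded. They cannot collide, because $z(x_j)=j$ for
$0\le j\le L$. The branch therefore extends to all of $[0,1]$.
\end{proof}

We record three consequences. First, $x_L=\log L+O(1)$ and $\tau(x_j)\asymp L+1-j$ for $0\le j\le L$.
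Second, an interval $[x,x+1]$ with $0\le x\le x_L$ contains $O(\tau(x))$ roots. With $D_j=z'(x_j)$, this gives
\begin{equation}\label{sample}
\sum_{j:\,x_j\in I}D_j^{-1}\le C\qquad\text{for every unit interval }I\subset\R .
\end{equation}
Third, on $(x_j,x_{j+1})$ the function $s$ goes from $-\frac12$ to $\frac12$. For $0\le j<L$ this interval
has length $O(1/\tau(x_j))$, and $|z''|\le C\tau(x_j)$ on it. By the trapezoid rule the integral of $s$ over
it is $O((L+1-j)^{-2})$. Hence
\begin{equation}\label{osc}
\Big|\int_0^xs\Big|\le C\qquad\text{for }|x|\le x_L .
\end{equation}

\subsection{An exact formula for the strip}\label{s:exact}

Define
\[
\Lambda(x)=\frac{\cosh ax-\cos\frac{3\gamma}2}{\cosh ax-\cos\frac\gamma2},\qquad
\rho=-\frac{(\log\Lambda)'}{2\pi},\qquad S(x)=\frac{\sinh ax}a,\qquad
c_a=\frac{2a\cos\gamma}{\sin(\gamma/2)} .
\]
At $a=0$ this means $S(x)=x$ and $c_0=8/\pi$.

\begin{lemma}\label{l:exact}
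For $0\le a<1$ and the roots of Lemma~\ref{l:roots},
\begin{equation}\label{exact}
1-P_L=c_a\sum_{j,k=1}^L\rho(x_j)\,(J^{-1})_{jk}\,S(x_k).
\end{equation}
\end{lemma}

\begin{proof}
\emph{The transfer matrix.} We use the loop representation \cite{BKW}, in which each closed loop has weight
$\sqrt q$. A section of the strip meets $N$ strands, numbered from the free side. The transfer matrix is
\[
T=U_{\rm e}U_{\rm o},\qquad U_{\rm o}=\prod_{i=1}^L(1+e_{2i-1}),\qquad U_{\rm e}=\prod_{i=1}^L(1+e_{2i}),
\]
where the $e_j$ are Temperley--Lieb generators. The factor $U_{\rm o}$ adds horizontal bonds and $U_{\rm e}$
adds vertical bonds. On link patterns with one through-line, $T$ is nonnegative and primitive. Hence $P_L$
exists and is analytic in $\sqrt q>0$. It is the probability that strand $1$ at a given section lies on the
through-line.

Represent $e_j$ on spins $j,j+1$ of $(\mathbb C^2)^{\otimes N}$ by $\chi\chi^{\mathsf T}$, where
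$\chi=e^{i\gamma/2}|{\uparrow\downarrow}\rangle+e^{-i\gamma/2}|{\downarrow\uparrow}\rangle$. Map a link
pattern to the tensor product with $\chi$ on each arc and $\uparrow$ on the through-line. This intertwines
the two actions and lands in the sector with $L$ down spins, which we call particles. The bilinear pairing of two
patterns is $\sqrt q$ to the number of closed loops that they form.

Let $T(h)$ be $T$ followed by a factor $h$ for a particle on site $1$. A closed loop through the extreme
strand $1$ has weight $e^{-i\gamma}$ when the spin there is down, and $e^{i\gamma}$ when it is up. The
through-line can only carry an up spin there. Suppose that the Perron eigenvalue $\Lambda_*$ is simple in the
$L$-particle sector. First-order perturbation theory then gives
\begin{equation}\label{HF}
\partial_h\log\Lambda_*(h)\big|_{h=1}=(1-P_L)\,\frac{e^{-i\gamma}}{2\cos\gamma}.
\end{equation}
Note that the images of the left and right Perron vectors are nonzero, because their pairing is positive.
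Note also that $\Lambda_*$ has maximal modulus in the sector. Indeed, each entry of $T^t$ is at most a
constant, independent of $t$, times the loop partition function of length $t$.

\emph{The eigenvectors.} Put $\theta=\gamma/4$. A gate $1+e_j$ acts as the identity on zero or two particles.
On the amplitudes of one particle at $(j,j+1)$ it acts by
\[
\mathsf m=\begin{pmatrix}1+e^{-i\gamma}&1\\1&1+e^{i\gamma}\end{pmatrix},\qquad
\mathsf m\begin{pmatrix}e^{2i\theta}\sin(\theta+v)\\ \sin(\theta-v)\end{pmatrix}
=\begin{pmatrix}\sin(3\theta+v)\\ e^{2i\theta}\sin(3\theta-v)\end{pmatrix}.
\]
Let $\varphi_v$ be the wave on $\Z$ whose incoming and outgoing amplitudes, at the gate $(j,j+1)$ of layer
$t$, are these two vectors times $\mu^t\zeta^j$. Consecutive layers match if
\[
\frac\mu\zeta=\frac{\sin(3\theta+v)}{\sin(\theta-v)},\qquad
\mu\zeta=\frac{\sin(3\theta-v)}{\sin(\theta+v)} .
\]
For $v=iax/2$ this is solved by $\mu=\Lambda(x)^{1/2}$ and $\zeta=e^{-i\pi p(x)}$.

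For positions $j_1<\dots<j_L$ take the wave function
$\sum\mathcal A(v_1,\dots,v_L)\prod_l\varphi_{v_l}(j_l)$, summed over permutations and sign changes of the
parameters $iax_l/2$. Singly occupied gates evolve it correctly. There are three other local situations. In
each, the outgoing amplitude of the wave minus the amplitude produced by the true layer is as follows, up to
factors that are invariant under the relevant exchange or sign change:
\begin{align*}
\text{two particles in one gate:}\quad&\sin(3\theta+v)\sin(3\theta-v')-\sin(\theta+v)\sin(\theta-v')\\
&\qquad=\sin2\theta\,\sin(\gamma+v-v'),\\
\text{idle site }1:\quad&G(v):=e^{2i\theta}\sin(3\theta-v)-h\sin(\theta-v)\\
&\qquad=e^{i(3\theta-v)}\sin2\theta-(h-1)\sin(\theta-v),\\
\text{idle site }N:\quad&\zeta^N\big(\sin(3\theta+v)-e^{2i\theta}\sin(\theta+v)\big)
=\zeta^Ne^{-i(\theta+v)}\sin2\theta .
\end{align*}
Choose
\[
\mathcal A=\pm\prod_jG(-v_j)\prod_{j<k}\sin(\gamma-v_j+v_k)\sin(\gamma+v_j+v_k),
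\]
where the sign is the determinant of the signed permutation. The first discrepancy cancels when the two
adjacent parameters are exchanged. The second cancels under $v_1\to-v_1$. The third cancels under
$v_L\to-v_L$, provided that
\begin{equation}\label{betheh}
e^{2\pi iz(x_j)}=e^{-2iv}\,\frac{G(-v)}{G(v)}\bigg|_{v=iax_j/2}\qquad(1\le j\le L).
\end{equation}
Here we used $\sin(m\gamma+v)/\sin(m\gamma-v)=e^{2\pi iF_m(x)}$. Each cancellation involves only the particles
of one gate or one idle site, so they can be performed one after another. Thus, if the wave function is
nonzero, it is an eigenvector of $T(h)$ with eigenvalue $\prod_j\Lambda(x_j)$.

At $h=1$ the right side of \eqref{betheh} equals $1$, so our roots solve it. Since $J$ is invertible, they
continue to complex $h$ near $1$. Differentiating at $h=1$ gives
\begin{equation}\label{dh}
\sum_kJ_{jk}\,\partial_hx_k=-\frac{e^{-i\gamma}\sinh ax_j}{2\pi\sin(\gamma/2)} .
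\end{equation}

\emph{The eigenvalue is the leading one.} Take $a=h=1$. Then $\det\mathsf m=1$, so $T$ is the $L$-th
exterior power of the $N\times N$ one-particle matrix $T_1$. The vectors
$G(-v_j)\varphi_{v_j}-G(v_j)\varphi_{-v_j}$ are nonzero, because the incoming amplitudes for $v_j$ and $-v_j$
are linearly independent. They are eigenvectors of $T_1$ with distinct eigenvalues $\Lambda(x_j)>1$. Our wave
function is a nonzero multiple of their exterior product.

Also $\mathsf m^{-1}$ is obtained from $\overline{\mathsf m}$ by changing the signs off the diagonal. Hence
$T_1^{-1}$ is similar to $\overline{T_1}$. The remaining eigenvalues of $T_1$ are therefore the $L$ numbers
$1/\Lambda(x_j)$ and one number of modulus $1$. So $\prod_j\Lambda(x_j)$ is a simple eigenvalue of $T$, strictly
larger in modulus than all others in the sector.

These properties persist for $(a,h)$ near $(1,1)$. For $a<1$ close to $1$ we conclude that
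$\Lambda_*(h)=\prod_j\Lambda(x_j)$, and \eqref{HF} and \eqref{dh} give \eqref{exact}. Both sides of \eqref{exact}
are analytic on $0<a<1$ and continuous at $0$, so it holds on $[0,1)$.
\end{proof}

As a check, take $q=1$ and $L=1$. Then $\Lambda(x_1)=4$ and \eqref{exact} gives $P_1=7/9$. Directly,
$1-P_1=y^2/2$, where $y=\frac12+\frac y4$ is the probability of no connection through one given neighbour.
This also gives $7/9$.

\subsection{Removing the Jacobian, and the case $q=4$}

\begin{lemma}\label{l:red}
Let $0\le a<1$ and $f(x)=S(x)\tanh x$. Then
\begin{equation}\label{red}
NP_L=-c_a\int_0^\infty f'(x)u(x)\,dx+o\big(S(\log L)\big).
\end{equation}
\end{lemma}

\begin{proof}
The transform of $g'\tanh$ is $i\sinh(\pi k/4)/\cosh(\pi k/2)$, and
$\log\Lambda=2\pi^2\int_{1/4}^{3/4}F_m'\,dm$. Comparing transforms, and evaluating the first one at $k=-ia$,
we get
\begin{equation}\label{ids}
\rho=g'\tanh+K*(g'\tanh),\qquad c_a\int_0^\infty fg'=1 .
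\end{equation}
Write $(J^{-1}N\rho)_j=\tanh x_j+\delta_j$, and extend $\delta$ to an odd vector. By \eqref{J}, \eqref{nlie}
and \eqref{ids},
\begin{gather}
D_j\delta_j+\sum_{|k|\le L}K(x_j-x_k)\delta_k=\eta(x_j),\label{lin}\\
\eta(x)=-\beta'(x)\tanh x+\int K(x-y)(\tanh y-\tanh x)\,du(y).\notag
\end{gather}
We claim that $|\eta(x)|\le C/(1+x^2)$, uniformly in $L$. Take $x>0$, integrate by parts and use $|u|\le2$.
The region $y>x/2$ contributes $O(e^{-x})$. The region $y<x/2$ contributes $O(K(x/2))$, by the monotonicity
of $K$. This proves the claim.

Let $m(x)=(1+\varepsilon|x|)^{3/4}$, $m_j=m(x_j)$ and $d_j=m_j\delta_j$. Multiply \eqref{lin} by
$m_j^2\delta_j$ and sum over $j$. We have $\sum K(x_j-x_k)d_jd_k\ge0$ and $|m_j/m_k-1|\le m(x_j-x_k)-1$.
Hence, with $K_\varepsilon=(m-1)K$,
\[
\sum_jD_jd_j^2\le\sum_jm_j\eta(x_j)d_j+\sum_{j,k}K_\varepsilon(x_j-x_k)|d_jd_k| .
\]
Since $2|d_jd_k|\le d_j^2D_j/D_k+d_k^2D_k/D_j$, the last sum is at most
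\[
\Big(\sup_j\sum_kK_\varepsilon(x_j-x_k)D_k^{-1}\Big)\sum_jD_jd_j^2 .
\]
By \eqref{sample} and dominated convergence, the supremum is below $\frac12$ for a small $\varepsilon$
independent of $L$. The Cauchy--Schwarz inequality and \eqref{sample} now give
$\sum D_jd_j^2\le4\sum m_j^2\eta(x_j)^2/D_j\le C$, and then
\[
\Big|\sum_{j=1}^L\delta_jS(x_j)\Big|\le C\Big(\sum_{j=1}^L\frac{S(x_j)^2}{m_j^2D_j}\Big)^{1/2}
=\begin{cases}O\big(L^a(\log L)^{-3/4}\big),&a>0,\\ O\big((\log L)^{3/4}\big),&a=0.\end{cases}
\]
In both cases this is $o(S(\log L))$. Up to this error, \eqref{exact} and \eqref{ids} give
$NP_L=c_a\big(N\int_0^\infty fg'-\sum_{j\ge1}f(x_j)\big)=c_a\int_0^\infty f\,du$. Integrating by parts
yields \eqref{red}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:strip} for $q=4$]
Here $f'-1$ is integrable on $[0,\infty)$. Beyond $x_L$ we have $u=-\tau$, whose integral is bounded. So
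\[
-\int_0^\infty f'u=\int_0^{x_L}(b+R*s-s)+O(1).
\]
The term $s$ contributes $O(1)$ by \eqref{osc}. The term $R*s$ contributes at most
$\int R(y)\min(x_L,C+|y|)\,dy=o(x_L)$. Finally $b(x)\to r=\frac12$. Hence $NP_L\sim\frac4\pi\log L$.
\end{proof}

\subsection{The largest roots}

Now let $0<a<1$. Put $W=\sqrt2N/\pi$ and use the variable $y=\log W-x$, in which $\tau\to e^y$ locally
uniformly. By \eqref{bounds}, every sequence of values of $L$ has a subsequence along which
$\log W-x_{L+1-k}$ converges to some $y_k$ for each $k\ge1$. Let $\nu(y)=\#\{k:y_k<y\}$. Dominated convergence
in the first form of \eqref{nlie} shows that
\begin{equation}\label{edge}
u_\infty:=\nu-e^y\ \text{ is bounded},\qquad Y(y_k)=k-\tfrac12,\quad\text{where }
Y=e^y-\sigma-K*u_\infty .
\end{equation}
We have $f'(x)\sim e^{ax}/2$ and $|u|\le C\min(1,e^y)$. Thus \eqref{red} gives, along the subsequence,
\begin{equation}\label{lim}
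W^{-a}NP_L\to-\frac{c_a}2\int_\R u_\infty(y)e^{-ay}\,dy .
\end{equation}

\begin{lemma}\label{l:unique}
At most one increasing sequence $(y_k)_{k\ge1}$ satisfies \eqref{edge}.
\end{lemma}

\begin{proof}
In this proof put $s=\nu-Y$. It is bounded, and $Y=e^y-r-R*s$. Let $m_\pm=\sup(\pm s)$; both are at least
$\frac12$. By \eqref{R},
\[
Y'\ge e^y-t_*,\qquad t_*:=r(m_++m_-)/\pi .
\]
For $y<y_1$ we have $s\le r+rm_+$. For $y_k<y<y_{k+1}$ we have $s-\frac12=Y(y_k)-Y(y)\le r(m_++m_-)$. As
$r\le\frac12$, these bounds give $m_+\le1+m_-$.

Where $e^y\ge t_*$, the function $Y$ increases up to the next root, so $-s\le\frac12$. Elsewhere
$-s\le Y\le t_*-r+rm_-$. If $m_->\frac12$, it would follow that $m_-\le(1+2m_-)/\pi-1$, which is impossible.
Hence $m_-=\frac12$ and $t_*\le1/\pi$, whereas $e^{y_1}=\frac12+r+R*s(y_1)\ge\frac12$. Thus $Y'\ge ce^y$ on
$[y_1,\infty)$, and
\begin{equation}\label{mono}
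Y\le\nu+\tfrac12\ \text{ everywhere},\qquad Y>\nu-\tfrac12\ \text{ where }\nu\ge1 .
\end{equation}
The trapezoid argument for \eqref{osc} now gives $\int_y^{y'}s=O(e^{-y})$ for $y'>y\ge y_1$. Since $a>0$, the
kernel $R$ decays exponentially. Splitting the convolution at $y/2$ and integrating by parts gives
$R*s(y)=O(e^{-cy})$. Therefore $e^{y_k}=k-\frac12+r+O(k^{-c})$.

If $(\tilde y_k)$ is a second solution, then $\sum|y_k-\tilde y_k|<\infty$. So $d=\nu-\tilde\nu$ is bounded
and integrable. By \eqref{mono}, $d\,(Y-\tilde Y)>0$ wherever $d\ne0$. On the other hand
$\int d\,(Y-\tilde Y)=-\int d\,(K*d)\le0$, because $\hat K\ge0$. Hence $d=0$.
\end{proof}

\subsection{The amplitude}

We solve \eqref{edge} by means of the equation of \cite{DT,BLZ}, written as
\begin{equation}\label{ode}
\psi''(w)=\big(\sigma^2+Q(w,E)\big)\psi(w),\qquad Q(w,E)=e^{2w}-Ee^{(2-a)w}.
\end{equation}
Here $0<a\le1$. Let $\psi(w,E)$ be the solution asymptotic to $(e^w/2)^\sigma/\Gamma(1+\sigma)$ at $-\infty$. It
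is $e^{\sigma w}$ times an entire function of $e^{2w}$ and $Ee^{(2-a)w}$. Thus
\begin{equation}\label{sym}
\psi(w+i\pi,E)=e^{i\pi\sigma}\psi(w,Ee^{-i\pi a}),\qquad \psi(w,0)=I_\sigma(e^w),
\end{equation}
where $I_\sigma$, and below $K_\sigma$, are the modified Bessel functions. Let $0<E_1<E_2<\dots$ be the
eigenvalues, that is, the values of $E$ for which $\psi$ decays at $+\infty$.

For $E>0$ and $X\le\infty$, let $M_X(E)$ be the number of zeros of $\psi(\cdot,E)$ in $(-\infty,X)$, and put
$t_X(E)=\frac1\pi\int_{-\infty}^X(-Q)_+^{1/2}dw$. We omit the index when $X=\infty$. By Sturm's theorem
$M(E)=\#\{k:E_k<E\}$, and a beta integral gives
\[
t(E)=BE^{1/a},\qquad B=\frac{\Gamma(\frac1a-\frac12)}{2\sqrt\pi\,\Gamma(\frac1a)} .
\]

\begin{lemma}\label{l:ode}
For $0<a<1$, the sequence $y_k=\log t(E_k)$ satisfies \eqref{edge}, and
\begin{equation}\label{trace}
\int_0^\infty\big(M(E)-t(E)\big)\frac{dE}{E^2}=\frac{\Gamma(2-\frac{3a}2)\,\Gamma(\frac{a-1}2)}{4\sqrt\pi}.
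\end{equation}
\end{lemma}

\begin{proof}
\emph{Counting zeros.} We claim that
\begin{equation}\label{weyl}
|M_X(E)-t_X(E)|\le C,
\end{equation}
uniformly in $X$, in $E$, and in $a$ in compact subsets of $(0,1]$. Let $w_0=a^{-1}\log E$ be the turning
point. For $w<w_0$ put $\lambda=\sqrt{-Q}$ and $\xi=\int_{-\infty}^w\lambda\in(0,\pi t)$. Then
$\Psi=\lambda^{1/2}\psi$ solves $\Psi_{\xi\xi}+(1-V)\Psi=0$, with
\[
V=\lambda^{-2}\big(\sigma^2-\tfrac14((\log\lambda)')^2+\tfrac12(\log\lambda)''\big).
\]
If $w_0-w\ge1$, the bracket is bounded and $\xi\asymp\lambda$. If $w_0-w\le1$, it is $O((w_0-w)^{-2})$ and
$\pi t-\xi\asymp(w_0-w)\lambda$. Thus $|V|\le C\min(\xi,\pi t-\xi)^{-2}$.

The Pr\"ufer angle of $\Psi$ has derivative $1+O(|V|)$. So the number of zeros in any subinterval of
$1\le\xi\le\pi t-1$ is its length divided by $\pi$, up to $O(1)$. The two end regions contain $O(1)$ zeros
by Sturm comparison. Indeed, $Ee^{(2-a)w}\le C$ on the half-line where $\xi\le1$, and in the remaining region the
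length in $w$ times $\max\lambda$ is bounded. Beyond $w_0$ there is at most one zero. This proves \eqref{weyl}.

\emph{Growth of $\psi$.} For finite $X$, the function $E\mapsto\psi(X,E)$ is entire of order at most
$\frac12$. Its zeros are the Dirichlet eigenvalues $E_{k,X}$ on $(-\infty,X)$, which are counted by $M_X$. For
$E\notin[0,\infty)$, Hadamard's theorem and Cauchy's formula for the principal square root give
\begin{align*}
\log\frac{\psi(X,E)}{\psi(X,0)}&=-\int_0^\infty\frac{E\,M_X(E')}{E'(E'-E)}\,dE',\\
\int_{-\infty}^X(\sqrt Q-e^w)\,dw&=-\int_0^\infty\frac{E\,t_X(E')}{E'(E'-E)}\,dE' .
\end{align*}
Subtract and let $X\to\infty$. Dominated convergence applies by \eqref{weyl}, and because
$|M_X-t_X|\le t$ below $E_1$. With the asymptotics of $I_\sigma$ we get
\begin{equation}\label{growth}
\begin{gathered}
\psi(X,E)\sim\frac1{\sqrt{2\pi}}\exp\Big(-\frac X2+\int_{-\infty}^X\sqrt Q\,dw+H(E)\Big),\\
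H(E)=-\int_0^\infty\frac{E\,(M-t)(E')}{E'(E'-E)}\,dE' .
\end{gathered}
\end{equation}
Put $y=\log t(E)$ and $u_\infty(y)=M(E)-t(E)$, which is bounded. The substitution $E'=Ee^{a(y'-y)}$ and
\eqref{Fm} give, for $E>0$,
\[
\operatorname{Im}H(Ee^{-i\pi a})=\pi\,(K*u_\infty)(y).
\]

\emph{Quantization.} For $E=E_k$ the solution is recessive at $+\infty$. There is therefore a real
$C_k\ne0$ such that
\[
\psi(w,E_k)\sim C_k\exp\Big(-\frac w2-\int_{w_0}^w\sqrt Q\Big)
\qquad(\operatorname{Re}w\to\infty,\ \ 0\le\operatorname{Im}w\le\pi),
\]
where $\sqrt Q=e^w(1-E_ke^{-aw})^{1/2}$. This is the Liouville--Green theorem \cite[Ch.~6, \S11]{Olver}: in the
variable $\xi=\int\sqrt Q\sim e^w$ the equation is $\Psi_{\xi\xi}=(1+O(\xi^{-2}))\Psi$, and its recessive
solution keeps its asymptotic form in closed subsectors of $|\arg\xi|<3\pi/2$.

The function $Q$ has no zero in $0<\operatorname{Im}w\le\pi$. Deform the path of integration so that it runs
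from $w_0$ to $-\infty$ just above the real axis, and returns along $\operatorname{Im}w=\pi$. This gives
\[
\int_{w_0}^{X+i\pi}\sqrt Q=-i\pi t(E_k)-\int_{-\infty}^X\sqrt{Q(w,E_ke^{-i\pi a})}\,dw .
\]
Insert this and \eqref{growth} in \eqref{sym} and compare arguments. We find
\[
Y(y_k)=t(E_k)-\sigma-K*u_\infty(y_k)\in\tfrac12+\Z .
\]
The left side is continuous in $a\in(0,1]$. Indeed, if $E$ is not an eigenvalue, then $\psi\psi'>0$ at some
point beyond $w_0$, and no zero can follow that point. So $M(E)$ is locally constant in $a$. Hence each
$E_k$ is continuous, and \eqref{weyl} allows passage to the limit in the convolution. At $a=1$ we have $\sigma=0$,
$K=0$ and $t(E)=E/2$. The eigenfunctions are then $\exp(-e^w)$ times Laguerre polynomials in $2e^w$, with
$E_k=2k-1$. Therefore $Y(y_k)=k-\frac12$ for all $a$, which is \eqref{edge}.

\emph{The trace.} Let $a<1$ and $x_*=e^X$. The sum $\sum_k1/E_{k,X}$ is the trace of the Dirichlet Green
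function at $E=0$ against the weight $e^{(2-a)w}$. With $x=e^w$ this yields
\[
\int_0^\infty(M_X-t_X)\frac{dE}{E^2}
=\int_0^{x_*}x^{1-a}\Big(I_\sigma(x)K_\sigma(x)-I_\sigma(x)^2\frac{K_\sigma(x_*)}{I_\sigma(x_*)}-\frac1{2x}\Big)dx .
\]
The middle term contributes $O(x_*^{-a})$. For $0<\alpha<1$ one has the classical Mellin transform
\[
\int_0^\infty x^{\alpha-1}I_\sigma K_\sigma\,dx
=\frac{\Gamma(\frac\alpha2)\Gamma(\sigma+\frac\alpha2)\Gamma(\frac{1-\alpha}2)}{4\sqrt\pi\,\Gamma(1+\sigma-\frac\alpha2)} .
\]
Since $I_\sigma K_\sigma=1/(2x)+O(x^{-3})$, subtracting $1/(2x)$ continues it to $1<\alpha<3$. Taking
$\alpha=2-a$ and $X\to\infty$ gives \eqref{trace}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:strip} for $q<4$]
By Lemmas~\ref{l:unique} and~\ref{l:ode}, all subsequential limits in \eqref{lim} coincide. Since
$e^{-ay}dy=a^{-1}B^{-a}E^{-2}dE$, we obtain
\[
NP_L\sim-\frac{\cos\gamma}{\sin(\gamma/2)}\Big(\frac WB\Big)^a\,
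\frac{\Gamma(2-\frac{3a}2)\Gamma(\frac{a-1}2)}{4\sqrt\pi}.
\]
The reflection formula gives $-\cos\gamma\;\Gamma(\frac{a-1}2)=\pi/\Gamma(\frac{3-a}2)$. With $N\sim2L$ and
$W\sim2\sqrt2L/\pi$, this is \eqref{A}.
\end{proof}

\subsection{The half-plane and the square}

Let $1\le q\le4$. We use the FKG inequality, the domain Markov property, comparison of boundary conditions,
and two crossing estimates that hold uniformly in the boundary conditions.
\begin{itemize}
\item[(C1)] A rectangle of bounded aspect ratio, whose distance from the boundary is at least comparable to its
size, has an open crossing with probability bounded below. The same holds for dual crossings \cite{DST}.
\item[(C2)] For $q<4$ this holds for every discrete quadrilateral of bounded extremal distance, even if it
touches the boundary \cite[Theorem 1.2]{DMT}.
\end{itemize}
By comparison of boundary conditions, (C1) also supplies dual paths that end on a straight free boundary,
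and open paths that end on a straight wired one.

Suppose that two FK measures $\phi,\phi'$ both contain the half-box $\Bx_{n'}$, with its base on a free
boundary. If $n'\ge2n$ and $\mathcal E$ is an increasing event in $\Bx_n$, then
\begin{equation}\label{mix}
\phi(\mathcal E)\le\big(1+C(n/n')^c\big)\phi'(\mathcal E).
\end{equation}
Indeed, given $\mathcal E$, a dual half-circuit separates $\Bx_n$ from $\partial\Bx_{n'}$ with probability at least
$\max(c,1-C(n/n')^c)$. Inside the outermost one the measure is free, and so it is dominated by $\phi'$.

\begin{proof}[Proof of Theorem~\ref{t:order}]
By \eqref{mix}, $P_{2n}\le C\pi_+(n)$. For the converse, fix a large integer $k$. Let $\mathcal E_n$ be the event that
$0$ is connected to height $n$ inside $[-kn,kn]\times[0,n]$, and let $\phi_+$ be the half-plane measure. If
$0\lr\partial\Bx_{kn}$ and $\mathcal E_n$ fails, then $0\lr\partial\Bx_n$ and one of two rectangles of size
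$(k-1)n\times n$ is crossed lengthwise. By (C1),
\begin{equation}\label{rec}
\pi_+(kn)\le\phi_+(\mathcal E_n)+Ce^{-ck}\pi_+(n),\qquad \phi_+(\mathcal E_n)\le P_n .
\end{equation}
Theorem~\ref{t:strip} gives $P_{kn}\ge cP_n/k$, with $c$ independent of $k$ and $n$. For large $k$ it follows that
\[
\frac{\pi_+(kn)}{P_{kn}}\le Ck+\frac12\,\frac{\pi_+(n)}{P_n}.
\]
Iterating, and using that $\pi_+$ is decreasing, we get $\pi_+(n)\asymp P_n$. With this known, \eqref{rec} also
gives $\phi_+(\mathcal E_n)\ge c'P_n$ for a sufficiently large fixed $k$.

Now let $x$ be a site of the free arc of the square, at distance $d$ from the wired arc. Compare the square
near $x$ with a half-plane that contains it. By \eqref{mix},
\begin{equation}\label{dom}
\mathbb P(x\lr\text{wired arc})\le CP_d .
\end{equation}
Suppose next that $x$ is on the same side as the wired segment, with $C\le d\le L/8$. Put
$n=\lfloor d/(4k)\rfloor$. By \eqref{mix}, the translate of $\mathcal E_n$ to $x$ has probability at least $cP_d$.
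Add a horizontal open crossing between the heights $n/2$ and $n$, which spans the rectangle of $\mathcal E_n$ and
extends over the wired segment, and a vertical crossing that joins it to the segment. By (C1) and FKG this costs a
constant factor. So \eqref{dom} is sharp for these sites. Therefore $\mathcal N_L\asymp\sum_{d\le L}P_d$, and
Theorem~\ref{t:strip} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:square}]
We use a one-arm coupling of the kind found in \cite{GPS,CF}. Let $\phi$ be the measure on $LD$ and
$\mathcal W$ its wired arc. Fix $0<\varepsilon\ll\delta\ll1$. Let $U$ be the half-disc of radius $\varepsilon L$ at
$x_L$, and let $\partial$ be the outer boundary of the half-box of size $\delta L$ at $x_L$. We claim that
\begin{equation}\label{couple}
\big|\phi(x_L\lr\mathcal W\mid x_L\lr\partial)-\phi(U\lr\mathcal W\mid U\lr\partial)\big|\le C(\varepsilon/\delta)^c .
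\end{equation}
Sample $\phi$ and the two conditioned measures bond by bond, with common uniform variables. By FKG, every
revealed bond that is open in the unconditioned sample is open in the other two. Reveal bonds outwards from
$U$, up to the innermost open half-circuit $\mathcal C$ around $U$ of the unconditioned sample. By (C2), it is
found before $\partial$ except with probability $C(\varepsilon/\delta)^c$. Outside $\mathcal C$ the two
conditioned samples then have the same law: the FK measure wired on $\mathcal C$ and conditioned on
$\mathcal C\lr\partial$. In both, the event in \eqref{couple} becomes $\mathcal C\lr\mathcal W$. This proves the claim.

By FKG and (C2), both probabilities in \eqref{couple} are at least some $c(\delta)>0$. Hence
\[
\frac{\phi(x_L\lr\mathcal W)}{\phi(U\lr\mathcal W)}
=\big(1+O_\delta(\varepsilon^c)\big)\frac{\phi(x_L\lr\partial)}{\phi(U\lr\partial)} .
\]
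By \eqref{mix}, the last quotient is the same for any two choices $(D,x)$ and $(\tilde D,\tilde x)$, up to a factor
$1+O(\delta^c)$.

Up to a change of $O(1)$ in the radius, $U\lr\mathcal W$ means that the interface meets $U$. Apply (S1), and then
(S2) after the map $e^{\pi\Phi}$, which is analytic near $x$ by reflection. The upper and lower limits of
$\phi(U\lr\mathcal W)$ as $L\to\infty$ are then both asymptotic to $c_\kappa(\varepsilon|\Phi'(x)|)^\sigma$ as
$\varepsilon\to0$. Letting $L\to\infty$, then $\varepsilon\to0$, then $\delta\to0$, we obtain
\begin{equation}\label{ratio}
\frac{\phi(x_L\lr\mathcal W)}{\tilde\phi(\tilde x_L\lr\tilde{\mathcal W})}\to
\frac{|\Phi'(x)|^\sigma}{|\tilde\Phi'(\tilde x)|^\sigma}.
\end{equation}
Take $\tilde D=[-M,M]\times[0,1]$ and $\tilde x=0$, with the top wired and the bottom free. If the lateral sides
are free, the denominator on the left is at most $P_L$. If they are wired, it is at least $P_L$. In both cases
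$|\tilde\Phi'(0)|\to1$ as $M\to\infty$. Thus $\phi(x_L\lr\mathcal W)\sim|\Phi'(x)|^\sigma P_L$, which is the first
formula in \eqref{square}. The bound \eqref{dom} holds in $LD$ with the same proof, and $\sigma<1$. The second
formula therefore follows by dominated convergence.
\end{proof}

\section{Conclusions}

We have found the leading asymptotics of the boundary touching probability of the FK interface in a strip,
for integer and non-integer $q$ in $(0,4]$. For $1\le q<4$ the power law fitted in \cite{GR} is asymptotically
exact, and its prefactor is given by \eqref{A} and \eqref{square}. At $q=4$, where $d_b=0$, the mean number of
touching points still grows like $(\log L)^2$.

Only Theorem~\ref{t:square} relies on the convergence to SLE in \cite{OA1}. For $q<1$ our result is limited to
the strip, because the passage to other domains uses the FKG inequality. At $q=4$ we obtain the order of
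$\mathcal N_L$ but not its prefactor, because (C2) is not available. The bulk amplitude associated with $d_f$ is not
computed here.

\end{document}
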